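\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Half}{{\mathbb H}}
\newcommand{\Disk}{{\mathbb D}}
\newcommand{\energy}{{\mathcal E}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{\sc Conformal invariance of dense self-avoiding walk on the Manhattan lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that self-avoiding walk on the Manhattan lattice, with any fugacity
$x\geq5$, converges to chordal $SLE_8$ in the natural parametrization. This is the
supercritical part of a conjecture of Smirnov, for this lattice and this range of
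$x$. The result is stable under weak finite-range interactions. It also holds for
dense lattice trees and for weakly interacting spanning trees, and the branches of
the latter have the same scaling limit as loop-erased random walk.
\end{abstract}

\section{Introduction}

Self-avoiding walk with fugacity $x$ is the measure that gives weight
$x^{|\gamma|}$ to each self-avoiding path $\gamma$ between two boundary points of a
domain, where $|\gamma|$ is the number of steps. We study it on the Manhattan
lattice, the square grid whose rows and columns are one-way streets of alternating
direction. A few definitions are needed to state the result.

Call the points of $\Z^2=\Z+i\Z$ \emph{primal} vertices and the points of
$\Z^2+\frac{1+i}2$ \emph{dual} vertices. A \emph{corner} is a segment from a primal
vertex to one of the four nearest dual vertices. The corners cut the plane into
\emph{diamonds}, each of which has a primal edge and a dual edge as its diagonals.
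The midpoints of the corners form a square grid of mesh $1/2$. Orienting its edges so
that every corner is crossed with its primal endpoint on the left gives the Manhattan
lattice.

A \emph{lattice domain} $(\Omega,a,b)$ is a bounded simply connected domain whose
boundary consists, in counterclockwise order, of a corner $a$, a dual path $\beta$, a
corner $b$, and a primal path $\alpha$ disjoint from $\beta$. Let $D$ be a Jordan
domain whose boundary has zero area, with distinct boundary points $a,b$. Let
$(D_n,a_n,b_n)$ be Jordan lattice domains such that $a_n/n\to a$, $b_n/n\to b$, and
$n^{-1}\partial D_n\to\partial D$ uniformly as curves, up to parametrization.

An \emph{interaction of range $R$} is a real function $\Phi$ of the set of steps that
a walk takes in the diamonds meeting $[-R,R]^2$. We require $\Phi$ to be invariant under
the quarter turn about the origin. Let $\gamma_n$ be a self-avoiding walk on the
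Manhattan lattice in $D_n$, from the midpoint of $a_n$ to the midpoint of $b_n$, with
\begin{equation}\label{model}
 \Prob\{\gamma_n=\gamma\}\ \propto\ x^{|\gamma|}\exp\Big\{-\sum_z\Phi(\gamma-z)\Big\}.
\end{equation}
The sum is over the $z\in\Z^2$ for which all the diamonds involved lie in
$\overline{D_n}$. The usual model is $\Phi=0$. We allow $x=\infty$, which means that
the walk must cross every corner in $D_n$. Walks are interpolated linearly, and a
curve stays at its endpoint once it gets there.

\begin{theorem}\label{main}
For every $R$ there is an $\epsilon_R>0$ with the following property. Suppose that
$5\leq x\leq\infty$ and that $\Phi$ has range $R$ with $\sup|\Phi|\leq\epsilon_R$.
Then there is a $\theta=\theta(x,\Phi)>0$ such that, for all domains as above,
\[ t\longmapsto n^{-1}\gamma_n(\theta n^2t) \]
converges in law, in the uniform norm, to chordal $SLE_8$ in $D$ from $a$ to $b$,
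parametrized by area.
\end{theorem}

When $x=\infty$ the walk is the contour of a spanning tree of the primal graph in $D_n$,
wired along $\alpha$. This tree is uniform if $\Phi=0$, and its branches are then
loop-erased random walks. A nonzero $\Phi$ can, for example, reward leaves or penalize bends.

\begin{theorem}\label{trees}
\begin{itemize}
\item[(i)] Let $x=\infty$, let $\Phi$ be as in Theorem \ref{main}, and let $z\in D$.
The branch of the tree from a vertex nearest to $nz$ to $\alpha$, scaled by $1/n$,
converges in law up to parametrization. The limit does not depend on $\Phi$. It is therefore
the scaling limit of the loop-erasure of simple random walk reflected on $\beta$
and stopped on $\alpha$.
\item[(ii)] Let $y\geq625$, and give weight $y^{\#\{\text{edges}\}}$ to each subtree of
the primal graph in $\overline{D_n}$ that contains $\alpha$, spanning or not. Then
the conclusion of Theorem \ref{main} holds for the contour of this lattice tree.
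\end{itemize}
\end{theorem}

Smirnov \cite{Smirnov} conjectured that self-avoiding walk converges to $SLE_8$ whenever $x$ is larger
than the critical fugacity $x_c$. The conjecture was made for the hexagonal lattice.
It is restated by Duminil-Copin, Kozma and Yadin \cite{DKY}, who proved that the
supercritical walk becomes space-filling. Theorem \ref{main} establishes the conjectured limit on the
Manhattan lattice for $x\geq5$. We do not treat the hexagonal lattice, or the range
$x_c<x<5$ (numerically, $x_c\approx0.58$).

The case $x=\infty$, $\Phi=0$ is exactly solvable \cite{Kasteleyn,DD}, and a great
deal is known about it. Lawler, Schramm and Werner \cite{LSW} proved convergence of
the contour to $SLE_8$ and of loop-erased walk to $SLE_2$. For the area
parametrization in the whole plane, see Holden and Sun \cite{HS}. Kenyon
\cite{Kenyon} found the exponent $3/4$ for the probability that loop-erased walk uses a
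given edge. Lawler \cite{Lawler} obtained this probability up to constants, which led
to convergence in the natural parametrization \cite{BLV,LV}. Yadin and Yehudayoff
\cite{YY} extended the $SLE_2$ limit to other planar graphs. All of these results
depend on an exact relation between the model and a Markov chain, and this relation
is lost as soon as $x<\infty$ or an interaction is added. We show that the scaling limit survives.
We do not prove the analogue of the lattice-scale estimate of \cite{Lawler}.
For another perturbation of a solvable model, interacting dimers, height fluctuations
have been analyzed by renormalization \cite{GMT}. Our method is different, and it has three steps.
\begin{itemize}
\item We complete the walk to the contour of a spanning tree, and prove an identity
which writes the law of this tree exactly as a mixture of weighted spanning tree
measures with conductances $1/3$ and $3$.
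\item The conductances have long-range dependence. We show that they nevertheless
obey a law of large numbers, with a limit that does not depend on the domain and is
invariant under the quarter turn. This is the source of conformal invariance.
\item We prove convergence to $SLE_8$ for every sequence of conductances that obeys
this law of large numbers.
\end{itemize}

The idea of treating an interacting model as a free one in a random environment comes
from work of Biskup and Spohn \cite{BS} on gradient fields, where the mixture is part
of the definition of the model. The second step combines a coupling of Feder and
Mihail \cite{FM} with a contraction argument of Dobrushin type \cite{BD}. The third
uses the martingale of \cite{LSW} and adapts compactness arguments of Schramm
\cite{Schramm}.

Section \ref{treesec} reviews spanning trees and completes the walk. The identity is
proved in Section \ref{identsec} and the law of large numbers in Section
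\ref{condsec}. Section \ref{rwsec} contains the random walk estimates, and the limit
is identified in Section \ref{limitsec}. The letter $C$ denotes a finite constant that may
change from line to line.

\section{Spanning trees and defects}\label{treesec}

Let $(\Omega,a,b)$ be a lattice domain. Boundary points that are different prime ends
are regarded as different points. The domain is made of whole diamonds and of
half-diamonds whose long side is on $\alpha$ or $\beta$. Let $E$ be the set of whole
diamonds, each identified with its primal diagonal. Let $G$ be the graph with edges
$E\cup\alpha$, and let $G^*$ be the graph formed by the dual diagonals and $\beta$.

A \emph{tree} is a set $T\subset E$ such that $T\cup\alpha$ is a spanning tree of $G$.
We write $T_e=1$ if $e\in T$, and $T_e=0$ otherwise. The dual diagonals of
$E\setminus T$ form a set $T^*$ such that $T^*\cup\beta$ is a spanning tree of $G^*$.
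Cutting each diamond along its diagonal in $T$ or $T^*$ divides $\Omega$ into a chain
of triangles from $a$ to $b$. The \emph{contour} $\lambda_T$ is the walk that takes
one step in each triangle. The map $T\mapsto\lambda_T$ is a bijection onto the
self-avoiding walks that cross every corner \cite[Section 4.1]{LSW}.

Given conductances $c=(c_e)_{e\in E}$, let $\Prob_c$ be the law on trees proportional
to $\prod_{e\in T}c_e$. Then $T^*$ has the corresponding law for the conductances
$1/c_e$. By Wilson's algorithm, $T$ can be built from $\alpha$ by adding, from any
sequence of vertices, the loop-erasures of random walks with conductances $c$, each
stopped on the part already built \cite[Chapter 4]{LP}. If the first $j$ triangles of
the chain are removed, what remains is a lattice domain, and the conditional law of the
rest of $T$ is $\Prob_c$ in that domain.

We now describe the perturbations that we can handle. A \emph{pattern} $P$ has a
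\emph{support} $A_P\subset E$, which is a nonempty set of closed diamonds with connected
union, a \emph{state} $\pi_P\in\{0,1\}^{A_P}$, and a weight $w_P\in\R$. Write
$|P|=\#A_P$. For a finite family of patterns, let
\begin{equation}\label{F}
 F(T)=\sum_\omega\prod_{P\in\omega}w_P\,1\{T=\pi_P\text{ on }A_P\},
\end{equation}
where $\omega$ runs over the sets of patterns with disjoint supports. A sequence of
laws on the trees of $D_n$ is called \emph{dilute} if each is proportional to a function of the
form \eqref{F}, and the following two conditions hold.
\begin{itemize}
\item For every $e\in E$,
\begin{equation}\label{dilute}
 \sum_{P:\,e\in A_P}|w_P|\,2^{|P|}\leq\frac18 .
\end{equation}
\item The patterns whose support does not touch $\partial D_n$ are those of a fixed
family in the plane, which is invariant under the translations of $\Z^2$ and the quarter turn.
\end{itemize}

\begin{theorem}\label{general}
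If the laws of $T_n$ are dilute, then $n^{-1}\lambda_{T_n}$ converges in law to chordal
$SLE_8$ in $(D,a,b)$, uniformly up to parametrization.
\end{theorem}

This is proved in Section \ref{limitsec}. It applies to the walk because of the next
proposition.

\begin{proposition}\label{complete}
Under the assumptions of Theorem \ref{main}, $\gamma_n$ can be coupled with a tree
$T_n$ so that the laws of $T_n$ are dilute and, with probability tending to one,
$\gamma_n$ and $\lambda_{T_n}$ are within distance $C\log n$ up to parametrization.
\end{proposition}

\begin{proof}
A walk $\gamma$ divides $D_n$ into a left part, bordered by $\alpha$, and a right part,
bordered by $\beta$. A \emph{defect} is a primal vertex on the right or a dual vertex
on the left. Defects are interior vertices. If a corner is crossed, neither of its
endpoints is a defect. If it is not crossed, its endpoints are on the same side, so
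exactly one of them is a defect. Hence, if $S$ is the set of defects,
\begin{equation}\label{length}
 |\gamma|=|\lambda_T|-4\,\#S ,
\end{equation}
where $|\lambda_T|$ is the same for all trees $T$. A \emph{cluster} is a connected component of
$S$ in $G$ or in $G^*$. Its support is the set of whole diamonds having a vertex in
the cluster. No corner joins two defects, so different clusters have disjoint supports.

Suppose that $u$ is a primal defect and that its neighbor $v$ in $G$ is not a defect. In the diamond
with diagonal $uv$ the walk takes exactly one step, between the two corners at $v$.
The four corners at $u$ are unused, so we may replace this step by the five-step
detour around $u$. The new walk has defect set $S\setminus\{u\}$. Dual defects are
removed in the same way.

For each cluster, choose uniformly a forest that joins each of its
vertices by a unique path to the set of neighbors of the cluster. Insert the detours
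along this forest, starting from the roots. The result is a contour $\lambda_T$. On the
support of a primal cluster, $T$ consists of exactly the edges of the forest. The same
holds for $T^*$ and a dual cluster. Thus a cluster together with a forest defines a
pattern. Conversely, suppose that $T$ agrees with some such patterns with disjoint supports. Then
the detours can be removed, starting from the leaves, and this inverts the construction.

First let $\Phi=0$. Give a pattern with $k$ defects the weight $x^{-4k}$ divided by
the number of forests of its cluster. By \eqref{length}, the law of $T$ is proportional to
\eqref{F}, and the invariance condition holds. A cluster of size $k$ has at most $3k+1$ diamonds in its support. At most
$(4\mathrm e)^{k-1}\leq11^{k-1}$ connected sets of size $k$ contain a given vertex
\cite[Lemma 2.1]{BCKL}, and a diamond has four vertices. So the sum in \eqref{dilute}
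is at most
\begin{equation}\label{count}
 \sum_{k\geq1}4\cdot11^{k-1}\,2^{3k+1}\,5^{-4k}=\frac{64}{537}<\frac18 .
\end{equation}

For general $\Phi$, write $\mathrm e^{-\Phi(\gamma-z)}=1+f_z$, where
$|f_z|\leq2\epsilon_R$, and expand the product over $z$. The steps of $\gamma$ in a
diamond $e$ are determined by $T_e$ and by which vertices of $e$ are defects. Hence
$f_z$ depends only on the restriction of $T$ to a \emph{box} of $m=m(R)$ diamonds and on
the old patterns that meet this box. A new pattern is a collection of boxes and mutually
disjoint old patterns, connected through overlaps, together with a state on their union
that extends the old states. Its weight is the product of the corresponding $f_z$ and old weights. The
law of $T$ is again proportional to \eqref{F}, and the invariance condition holds.

To check \eqref{dilute}, give each old pattern the mass $w_P2^{|P|}$ and each box the mass
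$2\epsilon_R4^m$, which accounts for the sum over its states. The mass of a collection is the product of the masses of its members. By \eqref{count} there is a
$\kappa>0$ such that the old patterns satisfy
$\sum_{P:e\in A_P}w_P2^{|P|}\mathrm e^{\kappa|P|}\leq\frac18-\kappa$. Choose $\epsilon_R$ with
$2\epsilon_R4^m\mathrm e^{m/8}\leq\kappa/m$. We bound the sum over connected collections by the sum
over rooted trees of overlapping members. A diamond lies in at most $m$ boxes. Induction on the depth therefore shows that the
trees rooted at a given box have total mass at most $\kappa/m$, and that those rooted at an old pattern $P$ have
total mass at most $w_P2^{|P|}\mathrm e^{\kappa|P|}$. Summing over the roots that contain $e$ gives
\eqref{dilute}.

Finally, removing a given cluster of size $k$ along a fixed forest is an injective map on walks,
and it multiplies the weight \eqref{model} by at least $5^{4k}\mathrm e^{-C(R)\epsilon_Rk}$. If $\epsilon_R$ is small, it follows that
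\begin{equation}\label{peierls}
 \Prob\{\text{a given vertex is in a cluster of size }k\}\leq 11^{k-1}600^{-k}.
\end{equation}
With probability tending to one, all clusters, and hence all detours, have diameter $O(\log n)$.
\end{proof}

\section{A mixture identity}\label{identsec}

We use the cluster expansion in the following form \cite{KP,Ueltschi}. Suppose that the patterns have
complex weights with $|z_P|\leq\bar z_P$, and that for some $p,q>0$ and every $e$,
\[ \sum_{P:\,e\in A_P}\bar z_P\,\mathrm e^{(p+q)|P|}\leq p. \]
Then $\sum_\omega\prod_{P\in\omega}z_P=\exp\sum_AU_A$, where $A$ runs over the connected unions of
supports. Each $U_A$ is an absolutely convergent power series with real coefficients in the $z_P$
with $A_P\subset A$, and it depends on no other patterns. Moreover,
$\sum_{A\ni e}\mathrm e^{q\,\#A}\|U_A\|\leq p$, where $\|U_A\|$ is the supremum of $|U_A|$ over all allowed weights.

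For $t\in\{0,1\}$ and $c\in\{\frac13,3\}$, define
\[ k(1,3)=k(0,\tfrac13)=\tfrac34,\qquad k(0,3)=k(1,\tfrac13)=\tfrac14 . \]

\begin{theorem}\label{identity}
If \eqref{dilute} holds, then for every $T$,
\begin{equation}\label{mix}
 F(T)=\sum_{c\in\{1/3,\,3\}^E}\mathrm e^{U(c)}\prod_{e\in E}k(T_e,c_e),\qquad U=\sum_AU_A .
\end{equation}
Here $U_A$ is a real function of the conductances in the connected set $A$, it is determined by
the patterns supported in $A$, and for every $e$,
\begin{equation}\label{Ubound}
 \sum_{A\ni e}\mathrm e^{\#A/7}\,\|U_A\|\leq\frac18,\qquad \sum_{A\ni e}\#A\;\|U_A\|\leq\frac13 .
\end{equation}
\end{theorem}

\begin{proof}
Let $j(t,c)=4k(t,c)-\frac32$, which equals $\frac32$ or $-\frac12$. Then
\[ \sum_ck(t,c)=1,\qquad\sum_ck(t,c)\,j(t',c)=1\{t=t'\}. \]
Put $z_P(c)=w_P\prod_{e\in A_P}j(\pi_P(e),c_e)$. The supports in \eqref{F} are
disjoint, so we can sum over each $c_e$ separately to see that
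\[ F(T)=\sum_c\Big[\sum_\omega\prod_{P\in\omega}z_P(c)\Big]\prod_ek(T_e,c_e). \]
The terms in the bracket have both signs. However, $|z_P|\leq|w_P|(3/2)^{|P|}$, and
\begin{equation}\label{slack}
 \tfrac32\,\mathrm e^{1/8+1/7}<2 .
\end{equation}
The cluster expansion therefore applies with $p=1/8$ and $q=1/7$. It shows that the bracket is the exponential of a
real number, and it gives the first bound in \eqref{Ubound}. The second follows because
$s\,\mathrm e^{-s/7}\leq7/\mathrm e<8/3$ for all $s$.
\end{proof}

The terms of \eqref{mix} are positive, so they define a joint law for $(T,c)$. Since
$k(1,c)/k(0,c)=c$, \emph{the conditional law of $T$ given $c$ is $\Prob_c$}. We write
$c^{(n)}$ for the random conductances obtained in this way in $D_n$.

\section{Estimate on the conductances}\label{condsec}

The law of $c^{(n)}$ contains the determinant of the weighted Laplacian as a factor, so it is not
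given by a local interaction. What makes it manageable is that a local change of the
network moves only a bounded number of edges of the tree, wherever those edges may be.

\begin{lemma}\label{cover}
If one conductance of a finite connected network is multiplied by $9$, the old and new
spanning trees can be coupled to differ in at most one edge on average. If one edge is
contracted, they can be coupled to differ in at most two edges.
\end{lemma}

\begin{proof}
We may assume that the edge $e$ is neither a loop nor a bridge. On the other edges, the tree
conditioned on $e\in T$ is stochastically dominated by the tree conditioned on $e\notin T$
\cite{FM}, \cite[Section 4.2]{LP}. All spanning trees have the same size, so in a monotone coupling these two trees differ in $e$ and
exactly one other edge. This gives the second claim. Changing $c_e$ affects neither
conditional law. Multiplying the odds of an event by $9$ changes its probability by at most
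$1/2$, and this gives the first claim.
\end{proof}

Let $\tau_z$ denote translation of a configuration by $-z$. A function is \emph{local} if it depends on finitely many
conductances.

\begin{proposition}\label{lln}
There is a stationary ergodic law $\nu$ for conductances on $\Z^2$, invariant under the
quarter turn and depending only on the family of patterns in the plane, such that for every
local $f$ and every closed square $Q\subset D$,
\begin{equation}\label{typical}
 n^{-2}\sum_{z\in nQ\cap\Z^2}f(\tau_zc^{(n)})\longrightarrow\area(Q)\,\nu(f)
\end{equation}
in $L^1$.
\end{proposition}

\begin{proof}
Fix $L$, and consider the squares of the grid $L\Z^2$ that lie in $D_n$ at distance at least
$2$ from the boundary. Let $E'\subset E$ be the set of edges whose midpoints are interior to these squares. Then
\[ M:=\#(E\setminus E')\leq Cn^2/L+o(n^2). \]
Define a second pair $(T',c')$ as follows. Contract all the edges outside $E'$ and set $c'=3$
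on them. In \eqref{mix}, keep only the factors $k$ with $e\in E'$, and only the $U_A$ for which $A$
consists of edges of $E'$ in a single square. The restrictions of $c'$ to the squares are then
independent, and their law depends only on $L$ and the family in the plane. We claim that
$c=c^{(n)}$ and $c'$ can be coupled so that the number $d$ of edges on which they differ satisfies
\begin{equation}\label{hamming}
 \E[d]\leq CM .
\end{equation}

Consider the following Markov chain on conductances. Given $c$, sample $T$ from $\Prob_c$,
choose $e\in E$ uniformly, and resample $c_e$ from its conditional law given $T$ and the other
conductances. The law of $c^{(n)}$ is the unique invariant law. The conditional log-odds of
$c_e=3$ are
\[ (2T_e-1)\log3+\Delta_eU(c), \]
where $\Delta_e$ is the difference between the values at $c_e=3$ and $c_e=1/3$. There is a similar chain for $c'$.

Run the two chains with the same $e$. By Lemma \ref{cover}, the trees
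can be coupled to differ in at most $d+2M$ edges on average. We sum over $e$ the probability that the two
resampled values differ in an optimal coupling. A difference between $T_e$ and $T'_e$ contributes
at most $1/2$. A probability is a $\frac14$-Lipschitz function of its log-odds, so by \eqref{Ubound} a
difference between $c_{e'}$ and $c'_{e'}$ contributes in all at most
\[ \frac14\sum_e\sup|\Delta_e\Delta_{e'}U|\leq\sum_{A\ni e'}\#A\;\|U_A\|\leq\frac13 . \]
Every discarded set $A$ touches a diamond outside $E'$. So the discarded terms and the edges outside
$E'$ contribute at most $CM$. The total is at most $\frac56d+CM$. Hence the conditional expectation
of $d$ after one step is at most
\[ d-\frac1{\#E}\Big(\frac d6-CM\Big). \]
Any invariant law of the coupled chain is a coupling that satisfies \eqref{hamming}.

Let $\nu_L$ be the law of the independent block field in the whole plane, translated by a uniform
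element of $\{0,\dots,L-1\}^2$. It is stationary, ergodic, and invariant under the quarter turn. Put
$[f]=\sum_e\sup|\Delta_ef|$. By \eqref{hamming} and the law of large numbers for independent blocks, the
left side of \eqref{typical} is within $C[f]/L+o(1)$ of $\area(Q)\,\nu_L(f)$ in $L^1$. Comparing two
values of $L$ shows that $\nu_L$ converges to a law $\nu$, with
\begin{equation}\label{nuL}
 |\nu(f)-\nu_L(f)|\leq C[f]/L .
\end{equation}
This proves \eqref{typical} and the invariance of $\nu$.

For ergodicity, let $f_N$ be the average of the
translates of $f$ over a square of side $N$, and let $g=|f_N-\nu(f)|$. Then $[g]\leq[f]$. Apply
\eqref{nuL} to $g$ and to $f$, and use the ergodicity of $\nu_L$. This gives
$\limsup_N\nu(|f_N-\nu(f)|)\leq2C[f]/L$ for every $L$, so $\nu$ is ergodic.
\end{proof}

Call a deterministic sequence of conductances \emph{typical} if \eqref{typical} holds for all $f$ and
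$Q$. Countably many $f$ and $Q$ suffice. So every subsequence has a further subsequence along
which $c^{(n)}$ is almost surely typical.

Orient the primal edges to the right and upward. For a function $u$ on primal vertices, $\nabla u(e)$
is its increment along $e$. For a function $v$ on dual vertices, $\nabla^*v(e)$ is its increment
along the dual edge obtained by turning $e$ counterclockwise by a right angle. The next proof is the oscillating test
function argument of homogenization theory \cite{JKO}.

\begin{proposition}\label{CR}
There is a $\sigma>0$, depending only on $\nu$, for which the following holds. Let $c^{(n)}$ be typical and let
$O\subset D$ be open. Suppose that $c^{(n)}\nabla u_n=\nabla^*v_n$ on the edges in $nO$, that
$\sum_{e\subset nO}|\nabla u_n(e)|^2$ is bounded, and that $u_n(n\,\cdot)$ and $v_n(n\,\cdot)$ converge locally uniformly in $O$ to
continuous functions $u$ and $v$. Then $\sigma u+iv$ is holomorphic.
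\end{proposition}

\begin{proof}
Identify stationary functions on edges with elements of $L^2(\nu)^2$. Let $\mathcal H$ and $\mathcal H^*$
be the closures of the sets of fields $\nabla g$ and $\nabla^*g$, where $g$ is a local function viewed as
a stationary function on primal or dual vertices. The spaces $\mathcal H$, $\mathcal H^*$ and the constants
are mutually orthogonal. A field orthogonal to $\mathcal H$ and $\mathcal H^*$ has no divergence and no curl.
Its two components are then stationary harmonic functions in $L^2$, so they are constant by ergodicity. Thus
\[ L^2(\nu)^2=\R^2\oplus\mathcal H\oplus\mathcal H^*. \]

For $p\in\R^2$, let $X\in\mathcal H$ minimize $\nu(c|p+X|^2)$. Then $c(p+X)$ is orthogonal to $\mathcal H$. Its mean is a
symmetric positive definite linear function of $p$. This linear map commutes with the quarter
turn, so it equals $p\mapsto\sigma p$ for some $\sigma>0$. Hence for every $\epsilon>0$ there are local functions $g,g^*$ and a local field $r$ such that
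\[ c\,(p+\nabla g)=\sigma p+\nabla^*g^*+r,\qquad\nu(|r|^2)\leq\epsilon^2 . \]
We take this identity as the definition of $r$, so that it holds for all conductances. Let $\varphi\in C_c^\infty(O)$. Evaluate
the identity at $c^{(n)}$, multiply by $n^{-1}\varphi(e/n)\nabla u_n(e)$, and sum over $e$:
\[ \frac1n\sum\varphi\;\nabla^*v_n\,(p+\nabla g)=\frac1n\sum\varphi\;\nabla u_n\,(\sigma p+\nabla^*g^*+r). \]
Summation by parts gives $\sum\nabla^*v_n\,\nabla(\varphi g)=0$. As $g$ is bounded, the term with $\nabla g$ is
$O(n^{-2}\sum|\nabla^*v_n|)=O(1/n)$. The same bound holds for the term with $\nabla^*g^*$. By the Cauchy--Schwarz
inequality and \eqref{typical}, the term with $r$ is at most $C\epsilon+o(1)$. Letting $n\to\infty$ and then
$\epsilon\to0$, we obtain $\sigma\partial_1u=\partial_2v$ and $\sigma\partial_2u=-\partial_1v$ in the sense of distributions.
\end{proof}

\section{Estimates on the random walk}\label{rwsec}

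In this section the conductances are arbitrary numbers in $[1/3,3]$, and the edges of $\alpha$ have conductance
one. Let $\Omega$ be a lattice domain and let $\psi:\Omega\to\Disk$ be a conformal map onto the unit disk. We identify vertices and paths with their
images, and we measure distances in $\overline\Disk$ unless we say otherwise. The disk of radius $r$ about $w$ is $B(w,r)$.
Let $\delta$ be the largest diameter of a diamond or half-diamond. By the Beurling estimate for Brownian motion \cite[Section 3.8]{Lbook},
\begin{equation}\label{mesh}
 \delta\leq C\operatorname{dist}(\psi^{-1}(0),\partial\Omega)^{-1/2},
\end{equation}
where this distance is Euclidean. Write $\energy_B(f)=\sum_{e\subset B}c_e|\nabla f(e)|^2$. Everything below also holds
for $G^*$, with $\beta$ in place of $\alpha$.

\begin{lemma}\label{osc}
Let $w\in\overline\Disk$ and $C\delta\leq r<R\leq1/8$. Let $A$ be empty, or a connected set of vertices of $G$ not contained
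in $B(w,4R)$. If $f$ vanishes on $A$ and is harmonic at the other vertices of $B(w,4R)$, then
\[ \energy_{B(w,2R)}(f)\leq C\max f^2,\qquad
 \big(\osc_{B(w,r)}f\big)^2\leq\frac{C\,\energy_{B(w,2R)}(f)}{\log(R/r)} . \]
In particular, if $A$ meets $B(w,r)$, then the random walk on $G$ started in $B(w,r)$ satisfies
\begin{equation}\label{beurling}
 \Prob\{\text{it leaves }B(w,4R)\text{ before hitting }A\}\leq C\,[\log(R/r)]^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Take a smooth function with Dirichlet integral at most $C$ that equals one on $B(w,5R/2)$ and zero outside $B(w,3R)$.
Pull it back to $\Omega$, which preserves the Dirichlet integral. Cut the whole diamonds along their primal diagonals,
and let $\varphi(u)$ be the mean of the pulled-back function over some triangle at the vertex $u$. The triangles chosen for adjacent vertices are joined
by a bounded chain of triangles with common sides. So the Poincar\'e inequality gives $\energy(\varphi)\leq C$. Since $f$ is
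harmonic wherever $\varphi^2f\neq0$,
\[ \energy(\varphi f)=\sum_{e=uv}c_e\,f(u)f(v)\,|\nabla\varphi(e)|^2 . \]
This gives the first bound.

For $r\leq s\leq R$, let $\Gamma_s$ be the curve $\psi^{-1}(\partial B(w,s))$, and let $V_s$ be the set of primal vertices
of the triangles that meet it. The edges of these triangles connect $V_s$, and every path of $G$ that leaves $B(w,s)$ meets $V_s$. In particular, $A$ meets
$V_s$ if it meets $B(w,s)$. By the maximum principle, $\osc_{B(w,r)}f\leq\osc_{V_s}f$.

For $z\in\Omega$, let $\rho(z)$ be the sum of
$|\nabla f(e)|$ over the edges $e\subset B(w,2R)$ that can be reached from $z$ by a path in $\Omega$ of Euclidean length at most $2$. Then
$\osc_{V_s}f\leq\int_{\Gamma_s}\rho\,|dz|$. The Cauchy--Schwarz inequality and a change of variables give
\[ \int_r^R\Big(\int_{\Gamma_s}\rho\,|dz|\Big)^2\frac{ds}s\leq2\pi\int_\Omega\rho^2\leq C\,\energy_{B(w,2R)}(f). \]
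This proves the second bound. For \eqref{beurling}, let $f$ be the probability in question.
\end{proof}

Now let $\Omega=D_n$. Fix $z_0\in D$ and normalize $\psi=\psi_n$ by $\psi_n(nz_0)=0$, $\psi_n'(nz_0)>0$. By Rad\'o's theorem
\cite[Theorem 2.11]{Pom}, the maps $n^{-1}\psi_n^{-1}$ converge uniformly on $\overline\Disk$. So it is enough to prove convergence of curves in the disk.
The arcs $\alpha$ and $\beta$ converge to complementary nontrivial arcs of the circle, and $\delta=O(n^{-1/2})$. The
\emph{$\epsilon$-times} of a path are the successive times at which it has moved distance $\epsilon$ from its position at the previous such time (or at time zero).

\begin{lemma}\label{wilson}
Fix $k$, and let $K_n$ be the union of $\alpha$ and the branches of $T$ from $k$ given vertices. Let $\epsilon>0$.
\begin{itemize}
\item[(a)] The number of $\epsilon$-times of a random walk before it hits $\alpha$ is tight, uniformly in the starting point.
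\item[(b)] The probability that two points of $K_n$ within distance $r$ of each other are joined in $K_n$ by an arc of diameter more than $\epsilon$ tends to zero
as $n\to\infty$ and then $r\to0$.
\item[(c)] There is an $N=N(\epsilon)$ such that, for every $w\in\overline\Disk$, every $r\leq2$ and all large $n$, one can find at most $N$ vertices in $B(w,2r)$ with the following property.
Add their branches at any stage of Wilson's algorithm. With conditional probability at least $1-\epsilon$, every vertex of $B(w,r)$ is joined in $T$ to the resulting subtree by a path
of diameter at most $\epsilon r$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix a small $r$ and a point $w$. Let $f(v)$ be the probability that the walk from $v$ hits $\alpha$ no later than it enters $B(w,r)$.
Suppose that $v\notin B(w,2r)$ and $f(v)>0$. By the maximum principle there is a path from $v$ to $\alpha$ on which $f\geq f(v)$. Applying \eqref{beurling} to the union of this
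path and $\alpha$ gives $f\geq f(v)/2$ on $B(v,r/C)$. A chain of such disks starting from $\alpha$ shows that, outside $B(w,3r)$, $f$ is bounded below by a positive constant depending on $r$.
So the number of crossings of the annulus $B(w,3r)\setminus B(w,r)$ has a geometric tail. Now cover $\overline\Disk$ by finitely many disks $B(w,r)$ with $r\leq\epsilon/10$.

(b) We use induction on $k$, the case $k=0$ being clear. Let $K$ be the subtree before the last branch is added, let $X$ be the last walk, and let $\ell$ be its loop-erasure.
Let $\mathcal A(r,r')$ be the event that $X$, after first coming within distance $r$ of $K$, hits $K$ before moving distance $r'$. For fixed $r'$, its probability tends to one
as $r\to0$, by \eqref{beurling}. On this event, the part of $\ell$ after any vertex within distance $r$ of $K$ has diameter at most $2r'$. Together with the induction hypothesis, this deals with the pairs
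that have a point in $K$.

For pairs on $\ell$, define a \emph{stem} as follows. Take an $(\epsilon/20)$-time $\tau$ of $X$, erase the loops of $X[0,\tau]$, and stop the resulting path at one of its
$(\epsilon/20)$-times. A stem is known at time $\tau$ and has diameter at least $\epsilon/20$. By (a), the number of stems is tight. Choose $r'$ so that
$\mathcal A(2r',\epsilon/10)$ has high probability. By \eqref{beurling}, if $r<r'$ is small enough, then with high probability the following holds for every stem: when $X$ first comes within distance $r$ of the
stem after time $\tau$, it hits the stem or $K$ before moving distance $r'$.

Suppose that these events occur, that $y$ precedes $y'$ on $\ell$ with $|y-y'|\leq r$, and that the arc between them has diameter more than $\epsilon$. Choose $y''$ on this arc at distance more than $\epsilon/3$ from both. There is an
$(\epsilon/20)$-time $\tau$ between the last visits of $X$ to $y''$ and to $y'$. The loop-erasure of $X[0,\tau]$ agrees with $\ell$ up to $y''$, and $X$ does not hit this part of $\ell$ after time $\tau$.
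So there is a stem, ending between $y$ and $y''$, which $X$ approaches within distance $r$ after time $\tau$ and does not hit. This stem has a vertex within distance $2r'$ of $K$.
Both $y''$ and $y'$ come after that vertex on $\ell$, which contradicts $\mathcal A(2r',\epsilon/10)$.

(c) Let $V_j$ be a set of $O(4^j)$ vertices that is $r2^{-j}$-dense in $\overline\Disk\cap B(w,r+r2^{-j/4})$. Add the branches from $V_{j_0},V_{j_0+1},\dots$ in turn, until $2^j$ is of order $n^{1/4}$.
Then add those from the remaining $O(n^2)$ vertices of $B(w,r)$. Once $V_j$ has been attached, \eqref{beurling} shows that a walk of the next stage is stopped with probability at least $1/2$ each time it moves distance $Cr2^{-j}$ within the region where $V_j$ is dense.
So it moves distance $r2^{-j/2}$ with probability at most $\exp(-2^{j/2}/C)$. For $j_0$ large, the sum of these probabilities over all the walks is less than $\epsilon$, and so is $2\sum_{j\geq j_0}2^{-j/2}$. The required vertices are those of $V_{j_0}$.
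\end{proof}

\begin{proposition}\label{fat}
For every $\epsilon>0$ there is an $r>0$ such that for all large $n$, with probability at least $1-\epsilon$, the triangles of every segment of $\lambda_T$ of diameter at least $\epsilon$ cover a disk of radius $r$.
\end{proposition}

\begin{proof}
It is enough to find such an $r$ along a subsequence of any given subsequence. By Lemma \ref{wilson}(c) we can choose $k$ vertices so that, with probability at least $1-\epsilon/2$, all branches from other vertices to $K_n$ have diameter less than $\epsilon/10$.
By (a), the $k$ branches are tight as curves up to parametrization \cite{AB}. Passing to a subsequence, we may assume that they converge almost surely. By (b), each limit is a simple arc or a point, and it meets $\alpha$ and the earlier limits only at its end. Let $K$ be the limit of $K_n$.

Almost surely $K$ contains no subarc of $\beta$. To see this, fix $w$ in the interior of $\beta$, and take a dual vertex near $(1-s)w$. By \eqref{beurling} for $G^*$, its branch in $T^*$ reaches $\beta$ inside $B(w,\sqrt s)$ with probability tending to one as $s\to0$.
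This dual branch would cross any primal path that is close enough to an arc of $\beta$ through $w$ with ends outside $B(w,2\sqrt s)$. Since $T$ and $T^*$ do not cross, the claim follows by using countably many $w$.

The curve $\lambda_T$ follows the contour of $K_n$, making a detour around each attached subtree. The contour of $K_n$ consists of at most $4k+1$ sides of arcs that contain no branch point in their interior. So a segment of $\lambda_T$ of diameter at least $\epsilon$ goes around all the subtrees attached to one side of some such arc of diameter at least $\epsilon/(10k)$.
Cut $K$ into finitely many arcs of much smaller diameter, cutting at all branch points. It suffices to show the following for each of these arcs $I$, and each side of the corresponding arc $I_n$ of $K_n$. Given $K_n$, with probability as close to one as we like, there is a disk of radius independent of $n$ all of whose primal vertices are attached to that side of $I_n$.

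Choose a point $w\notin\beta$ in the interior of $I$. Choose $R$ so small that the closure of $B(w,R)$ meets $K$ only in the interior of $I$. Apply (c) to $B(w,s)$, and apply \eqref{beurling} to the $N$ walks that it requires. If $s$ is small, then with probability close to one all the branches from $B(w,s)$ reach $I_n$ inside $B(w,R)$.
If $I\subset\alpha$, there is only one side, and any small disk in $B(w,s)\cap\Disk$ will do. Otherwise $w\in\Disk$. Complete $I$ to a Jordan curve, and assume that $R$ was chosen so that the added arc avoids the closure of $B(w,R)$. Then $B(w,s)\cap\Disk$ contains a closed disk inside the Jordan curve and another outside it.
For large $n$ the completed $I_n$ has different winding numbers about these two disks. So the branches from one disk all arrive on one side of $I_n$, and those from the other disk arrive on the other side.
\end{proof}

\section{Scaling limit}\label{limitsec}

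We use the following standard facts about chordal $SLE_8$ \cite{LSW,RS}. It is a continuous curve $\eta$ that fills the domain, its hull at time $t$ is $\eta[0,t]$, and its reversal is again an $SLE_8$. A fixed interior point is almost surely visited exactly once. In particular,
$\eta[0,t]\cap\eta[t,\infty)$ has zero area for all $t$.

Fix a typical sequence of conductances, and let $T$ have law $\Prob_{c^{(n)}}$. Compose $\psi_n$ with a convergent sequence of M\"obius maps so that $(D_n,a_n,b_n)$ is sent to $(\Half,0,\infty)$. The arc $\alpha$ goes to the negative axis.
Let $\Omega_j$ be the lattice domain that remains after the first $j$ triangles are removed. Let
\[ g_j(z)=z+2t_j/z+O(|z|^{-2}) \]
map the image of $\Omega_j$ conformally onto $\Half$, and let $W_j$ be the image of the tip of the curve.
Fix $M$, and stop as soon as $t_j\geq M$ or $|W_j|\geq M$. Until then, $o(1)$ denotes a quantity that tends to zero as $n\to\infty$, uniformly in $j$ and $T$.

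By \eqref{mesh}, the image under $g_j$ of the next triangle has diameter $o(1)$. So the increments of $t_j$ and $W_j$ are $o(1)$. By \cite[Proposition 3.46]{Lbook},
\begin{equation}\label{loewner}
 g_{j+1}(z)-g_j(z)=(t_{j+1}-t_j)\Big[\frac2{g_j(z)-W_j}+o(1)\Big]
\end{equation}
as long as $g_j(z)-W_j$ is bounded away from zero. This is the Loewner difference equation used in \cite{LV2}. By induction on $j$, it also shows that the removed triangles stay in a bounded subset of $\Half$ depending only on $M$, which justifies the use of \eqref{mesh}.

\begin{proposition}\label{driving}
As a function of $t=t_j$, the process $W_j$ converges in law, locally uniformly, to $\sqrt8\,B_t$, where $B$ is a standard Brownian motion.
\end{proposition}

\begin{proof}
Fix real numbers $y_-<0<y_+$ whose absolute values are large compared with $M$. Let $v$ be a primal vertex whose image is nearest to $y_+$. Let $H_j$ be the conditional probability, given the first $j$ triangles, that the branch from $v$ ends on $\alpha$ between $y_-$ and $0$. This is a martingale. We claim that
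\begin{equation}\label{observable}
 H_j=\Lambda\Big(\frac{W_j-g_j(y_-)}{g_j(y_+)-g_j(y_-)}\Big)+o(1),\qquad\Lambda(s)=\frac2\pi\arcsin\sqrt s .
\end{equation}

It is enough to prove this along a sequence of initial segments for which $g_j^{-1}$ converges locally uniformly, $W_j\to W$, and $g_j(y_\pm)\to Y_\pm$. We have $Y_-<W<Y_+$. By Wilson's algorithm, $H_j=u_n(v)$. Here $u_n$ is harmonic at the interior primal vertices of $\Omega_j$, equals one on the primal boundary between the tip and $y_-$, and equals zero on the rest of the primal boundary.

The bounded faces of the dual graph of $\Omega_j$ correspond to the interior primal vertices. So there is a function $v_n$ with $\nabla^*v_n=c^{(n)}\nabla u_n$ that vanishes on the dual boundary. It is harmonic for the conductances $1/c^{(n)}$ at all interior dual vertices, except the one next to the boundary edge on which $u_n$ jumps.

Apply Lemma \ref{osc} in $\Omega_j$, using $g_j$ followed by a fixed M\"obius map to pass to the disk. Applied to $u_n$ or $1-u_n$, the lemma shows that away from $Y_-$ the functions $u_n$ have locally bounded energy and are asymptotically equicontinuous up to the boundary. The same holds for $v_n$, since it has the same energy edge by edge.
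Let $u,v_\infty$ be subsequential limits. By Proposition \ref{CR}, $\sigma u+iv_\infty$ is holomorphic. Also $0\leq u\leq1$, and in half-plane coordinates
\[ u=0\text{ on }(-\infty,Y_-),\qquad u=1\text{ on }(Y_-,W),\qquad v_\infty=0\text{ on }(W,\infty). \]
By Schwarz reflection, $u$ extends to a bounded harmonic function in $\C\setminus(-\infty,W]$. It must be the harmonic measure of the two sides of $(Y_-,W)$. Using the map $\sqrt{z-W}$, we find
\[ u(Y_+)=\frac2\pi\arctan\sqrt{\frac{W-Y_-}{Y_+-W}} . \]
This proves \eqref{observable}.

Take $y_-=-sN$ and $y_+=(1-s)N$. Since $\Lambda''/\Lambda'=-\frac12\big(\frac1s-\frac1{1-s}\big)$, expanding \eqref{observable} gives
\[ \frac{H_j-\Lambda(s)}{\Lambda'(s)}=\frac{W_j}N+\Big(\frac1s-\frac1{1-s}\Big)\frac{8t_j-W_j^2}{4N^2}+O(N^{-3})+o(1). \]
Use $s=1/2$ and $s=1/3$, and let $N$ tend to infinity slowly with $n$. We obtain martingales
\[ X_j=W_j+o(1),\qquad X'_j=W_j^2-8t_j+o(1). \]
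Let $\langle X\rangle$ be the predictable quadratic variation of $X$. The martingale $Z=X'-X^2+\langle X\rangle$ satisfies $Z_j=\langle X\rangle_j-8t_j+o(1)$. The increasing process $\langle X\rangle_j+8t_j$ has bounded mean and increments $o(1)$.
Sample $Z$ at the times when this process passes a multiple of $\epsilon$, and at the final time. The increments of $Z$ between these times are at most $\epsilon+o(1)$, and their expected number is at most $C/\epsilon$. By Doob's inequality, $\E[\max_jZ_j^2]\leq C\epsilon+o(1)$.
Hence $\max_j|\langle X\rangle_j-8t_j|\to0$ in probability. The martingale functional central limit theorem now gives the result up to the stopping time, and $M$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Theorem \ref{identity} and Proposition \ref{lln}, it is enough to consider $\Prob_{c^{(n)}}$ for a typical sequence. Parametrize $\psi_n(\lambda_T)$ by the area of the images of its triangles. By Proposition \ref{fat}, these curves are tight in the uniform norm. For each rational $\epsilon$, the reciprocals of the radii in that proposition are also tight.
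Passing to a subsequence, we may assume that the curves, these reciprocals and the processes $W$ all converge almost surely. Let $\lambda$ be the limiting curve, viewed in $\Half$, and let $\eta$ be the $SLE_8$ driven by the limit of $W$. The curve $\lambda$ has the following property:
\begin{equation}\label{disk}
 \text{for all }s<s',\text{ some open disk in }\lambda[s,s']\text{ is disjoint from }\lambda[0,s].
\end{equation}

By \eqref{loewner}, if $t_j\to t$, then $g_j$ converges locally uniformly in $\Half\setminus\eta[0,t]$ to the Loewner map of $\eta$. By the Carath\'eodory kernel theorem, until $\lambda$ reaches $\infty$ the hull of $\lambda[0,s]$ equals $\eta[0,t(s)]$, where $2t(s)$ is its half-plane capacity. The function $t(s)$ is continuous and nondecreasing.

Let $O$ be a disk as in \eqref{disk}. It is connected and disjoint from $\lambda[0,s]$. So for each $t\leq t(s)$ it is either contained in $\eta[0,t]$ or disjoint from it. A continuous curve cannot pass from the second alternative to the first. Hence $O$ is disjoint from $\eta[0,t(s)]$, and so $O\subset\eta[t(s),t(s')]$.
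This shows that $t(s)$ is strictly increasing. Letting $s'\downarrow s$ gives $\lambda(s)=\eta(t(s))$. When $\lambda$ reaches $\infty$ it has therefore traced all of $\eta$, and by \eqref{disk} no time remains. Mapping back by $n^{-1}\psi_n^{-1}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Convergence up to parametrization follows from Proposition \ref{complete} and Theorem \ref{general}. It remains to count the steps.

Let $Q\subset D$ be a closed square, and let $S_n$ be the number of defects in $nQ$. Multiply the weight of each pattern by $\mathrm e^h$ for each of its defects in $nQ$. A pattern $P$ has at most $4|P|$ defects, and the inequality \eqref{slack} is strict. So \eqref{mix} and \eqref{Ubound} continue to hold for small complex $h$, with functions $U_A^h$ that are analytic in $h$. Summing \eqref{mix} over $T$ gives
\[ \E[\mathrm e^{hS_n}]=\E\big[\exp\{U^h(c^{(n)})-U^0(c^{(n)})\}\big]. \]
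By Cauchy's estimate and the exponential decay in \eqref{Ubound}, uniformly in $c$,
\[ U^h(c)-U^0(c)=h\sum_{z\in nQ\cap\Z^2}f(\tau_zc)+o(|h|n^2)+O(|h|^2n^2). \]
Here $f$ is the derivative of the whole-plane series $\sum_AU_A$ with respect to the logarithmic weight of defects at $0$ and $\frac{1+i}2$. It is a uniform limit of local functions. Take $h=s/n^2$ and apply Proposition \ref{lln}. The Laplace transforms converge, so $S_n/n^2\to\nu(f)\area(Q)$ in probability.

There are four corners per unit area, and each defect makes four of them unused. Since $\partial D$ has zero area, the measure that gives mass $n^{-2}$ to each vertex of $n^{-1}\gamma_n$ converges in probability to $\theta$ times area on $D$, where
\[ \theta=4\,(1-\nu(f)). \]
By \eqref{peierls}, $\theta>0$.

Let $\eta$ be parametrized by area, and let $t_*=\area(D)$. We may assume that these measures converge almost surely, and that $n^{-1}\gamma_n$ is reparametrized by $[0,t_*]$ so as to converge almost surely and uniformly to $\eta$. Let $n^2m_n(t)$ be the number of steps taken up to time $t$. Weak convergence, applied to the closed sets $\eta[0,t]$ and $\eta[t,t_*]$, gives
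\[ \limsup m_n(t)\leq\theta t,\qquad\limsup\,[m_n(t_*)-m_n(t)]\leq\theta(t_*-t). \]
Since $m_n(t_*)\to\theta t_*$, we have $m_n(t)\to\theta t$. The convergence is uniform because $m_n$ is monotone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trees}]
(i) By Lemma \ref{wilson}(a) and (b), the contour and the branch have joint subsequential limits $(\eta,\ell)$, where $\ell$ is a simple arc from $z$ to $\alpha$ that meets $\alpha$ only at its end. Let $t$ be the time at which $\eta$ visits $z$. The contour runs along one side of a branch before reaching its starting point, and along the other side afterwards. Hence
\[ \ell\subset J:=\eta[0,t]\cap\eta[t,\infty). \]
The set $J$ contains only one such arc. Indeed, two of them would enclose, together with $\alpha$, an open set that $J$ separates from both $a$ and $b$. This open set would lie in the hull of $\eta[0,t]$ and in the hull of the reversal of $\eta[t,\infty)$. It would therefore lie in $J$, which has zero area. So $\ell$ is a function of $\eta$, and this function does not depend on $\Phi$.

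(ii) The contours of the subtrees that contain $\alpha$ are exactly the walks with no dual defects. The defects are the vertices missed by the subtree. By \eqref{length}, the law of the contour is \eqref{model} with $x=y^{1/4}$ and $\Phi=0$, restricted to these walks. The proof of Theorem \ref{main} applies with the dual patterns left out.
\end{proof}

\end{document}
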